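\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}[1]{F\langle #1\rangle}

\begin{document}

\title[Lifting of polynomial automorphisms]
{On the lifting of polynomial automorphisms in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent{\bf Abstract.} We show that, over any field $F$, an
automorphism of $F[x,y,z]$ is induced by an automorphism of the free
associative algebra $\fa{x,y,z}$ if and only if it is tame. In
particular, in characteristic zero the Nagata automorphism and the
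Nagata coordinates have no lifts at all, whether or not the lift is
required to fix $z$. This is deduced from an explicit set of generators
of the whole group $\Aut\fa{x,y,z}$, which also shows that every
automorphism of $\fa{x,y,z}$ is stably tame. The main tool is a normal
form for a noncommutative analogue of locally nilpotent derivations.

\section{\bf Introduction and main results}

\noindent Throughout, $F$ is an arbitrary field. An automorphism of a
polynomial or free associative algebra is {\it elementary} if it fixes
all variables but one, and sends that one to a nonzero scalar multiple
of itself plus a polynomial in the others. Products of elementary
automorphisms are {\it tame}; all other automorphisms are {\it wild}.
Shestakov and Umirbaev \cite{SU} showed that the Nagata automorphism
$$\bigl(x-2y(y^2+xz)-(y^2+xz)^2z,\ \ y+(y^2+xz)z,\ \ z\bigr)$$
is wild in characteristic $0$. Umirbaev and Yu \cite{UY} showed, again
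in characteristic $0$, that its first two components, the {\it Nagata
coordinates}, occur in no tame automorphism. A recent preprint of Kuroda
\cite{K} extends the first result to characteristic at least $7$. Tame
automorphisms clearly come from the free associative algebra, which
leads to the following question (see \cite{UY,BY1}).

\medskip
\noindent{\bf The Lifting Problem.} Which automorphisms of
$F[x_1,\dots,x_n]$ are abelianizations of automorphisms of
$\fa{x_1,\dots,x_n}$? Is the Nagata automorphism one of them?
\medskip

\noindent When $n=2$ every automorphism lifts, because it is tame
\cite{J,vdK}. When $n=3$ the closest earlier result is that of
Belov-Kanel and Yu \cite{BY1}: an automorphism of $F[z][x,y]$ which is
wild over $F[z]$ has no lift {\it fixing $z$}. This leaves open the
lifts $(f,g,h)$ in which $h-z$ is a nonzero element of the commutator
ideal. The later paper \cite{BYE} treats the lifting of the automorphism
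group as a whole. We know of no earlier proof that some individual
polynomial automorphism has no lift.

Our main result settles the problem for $n=3$.

\begin{theorem}\label{lifting}
An automorphism of $F[x,y,z]$ can be lifted to an automorphism of
$\fa{x,y,z}$ if and only if it is tame.
\end{theorem}

\noindent We obtain it by finding generators of the automorphism group of
$A=\fa{x,y,z}$. Let the polynomial ring $R=F[z_l,z_r]$ act on
$F[z]$-bimodules, with $z_l$ and $z_r$ acting as left and right
multiplication by $z$. The elements of $A$ which are homogeneous of
degree one in $x,y$ form a free $R$-module $M=Rx\oplus Ry$. Each matrix
in $GL_2(R)$ thus defines an automorphism of $A$ fixing $z$, which we
call {\it $z$-linear}. A form $w=\alpha x+\beta y\in M$ is {\it reduced}
if $\gcd(\alpha,\beta)=1$, and {\it unimodular} if $\alpha R+\beta R=R$.
For a reduced form $w$ and an element $p$ of the subalgebra $\fa{w,z}$,
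put
$$\sigma_{w,p}=(x+\beta p,\ y-\alpha p,\ z).$$
This map fixes $w$ and $z$, so it is an automorphism with inverse
$\sigma_{w,-p}$. For $w=p=xz-zy$ it is, up to the sign of $p$, the Anick
automorphism, which is wild in characteristic $0$ by Umirbaev \cite{U}.

Let $\Gamma_z$ be the group generated by the $z$-linear automorphisms and
all $\sigma_{w,p}$. Let $\Gamma$ be the group generated by $\Gamma_z$ and
the permutations of $x,y,z$. Taking $w=y$, we see that $\Gamma$ contains
all tame automorphisms.

\begin{theorem}\label{main}
$\Aut\fa{x,y,z}=\Gamma$, and the stabilizer of $z$ is $\Gamma_z$.
\end{theorem}

\noindent The assertion about the stabilizer is due to Belov-Kanel and Yu
\cite{BY1,BY2}. We do not use their results, and our argument gives
another proof of it. The new assertion is the first one.

\begin{corollary}\label{nagata}
Let $\operatorname{char}F=0$. An automorphism of $F[z][x,y]$ which is
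wild over $F[z]$, for instance the Nagata automorphism, is not induced
by any automorphism of $\fa{x,y,z}$.
\end{corollary}

\begin{proof}
By \cite{SU} such an automorphism is wild over $F$. Apply Theorem
\ref{lifting}.
\end{proof}

\noindent Together with the preprint \cite{K}, Theorem \ref{lifting} gives
the same conclusion for the Nagata automorphism in characteristic at
least $7$. Recall that a {\it coordinate} is a component of an
automorphism.

\begin{corollary}
A polynomial in $F[x,y,z]$ is the image of a coordinate of $\fa{x,y,z}$
if and only if it is a component of a tame automorphism. In
characteristic $0$, neither Nagata coordinate is such an image.
\end{corollary}

\begin{proof}
Combine Theorem \ref{lifting} with the result of \cite{UY} quoted above.
\end{proof}

\noindent The next consequence, proved in Section 3, was known for
automorphisms fixing $z$ \cite{BY2}.

\begin{corollary}\label{stable}
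For every automorphism $(f,g,h)$ of $\fa{x,y,z}$, the automorphism
$(f,g,h,t)$ of $\fa{x,y,z,t}$ is tame.
\end{corollary}

\noindent Theorem \ref{main} rests on two results about double
derivations, which may be useful elsewhere. Let $G$ be a subalgebra of a
free associative algebra. Regard $G\otimes G$ as a bimodule by
$a(b\otimes c)d=ab\otimes cd$. For a derivation $D:G\to G\otimes G$
define $D^{(n)}:G\to G^{\otimes(n+1)}$ by $D^{(0)}=1$ and
$D^{(n+1)}=(D\otimes1^{\otimes n})D^{(n)}$. We call $D$ a {\it shift} if
$$(D\otimes1)D=(1\otimes D)D$$
and every element of $G$ is killed by some $D^{(n)}$. Elements of the
subalgebra $\ker D$ are {\it constants}. A shift is {\it admissible} if
it is nonzero and $\ker D$ is noncommutative. The basic example on $A$ is
$$\partial x=1\otimes1,\qquad \partial y=\partial z=0.$$
For an automorphism $\gamma$ we write
$D^\gamma=(\gamma^{-1}\otimes\gamma^{-1})D\gamma$.

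\begin{theorem}[on constants with a linear term]\label{constants}
Let $D$ be an admissible shift of $A$.

\noindent a) Some constant contains one of the words $x,y,z$ with a
nonzero coefficient.

\noindent b) If $Dz=0$, then some constant has a nonzero component of
degree one in $x,y$.
\end{theorem}

\noindent A shift $D$ of $A$ is {\it normal} if, for some reduced form $w$,
$$Dz=Dw=0,\qquad Dx,\ Dy\in\fa{w,z}\otimes\fa{w,z}.$$

\begin{theorem}[on the normal form]\label{normal}
For every admissible shift $D$ of $A$ there is $\gamma\in\Gamma$ such
that $D^\gamma$ is normal.
\end{theorem}

\begin{remark}
Corollary \ref{nagata} does not survive the addition of a variable: the
Nagata automorphism then becomes tame \cite{Sm}, and so it lifts. We make
no claim about the Lifting Problem for $n\ge4$.
\end{remark}

\section{\bf Proofs}

\noindent We use three classical properties of a free associative algebra
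$B$ over a field; see \cite[Chapters 2 and 6]{C}.

\begin{itemize}
\item[(C1)] Submodules of free $B$-modules are free, and the rank of a
free module is well defined.
\item[(C2)] $GL_2(B)$ is generated by elementary and diagonal matrices.
\item[(C3)] Two noncommuting elements of $B$ freely generate a free
subalgebra.
\end{itemize}

\noindent Let $G$ be a subalgebra of a free algebra. We identify the
domain $G\langle t\rangle=G*_FF[t]$ with
$\bigoplus_{n\ge0}G^{\otimes(n+1)}$ by writing $t$ for each tensor sign.
Shifts remain shifts when the ground field is extended.

\begin{lemma}\label{basic}
Let $D$ be a shift of $G$.

\noindent a) For $c\in F$, the formulas $\rho_c(t)=t$ and
$\rho_c(g)=\sum_nc^nD^{(n)}g$ $(g\in G)$ define an automorphism of
$G\langle t\rangle$, and $\rho_c\rho_{c'}=\rho_{c+c'}$.

\noindent b) Put $\rho=\rho_1$ and $\deg_Dg=\deg_t\rho(g)$. Then
$\deg_D(gg')=\deg_Dg+\deg_Dg'$. In particular, the factors of a nonzero
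constant are constants.

\noindent c) Let $V_n=\ker D^{(n)}=\{g:\deg_Dg<n\}$. Then
$D(V_{n+1})\subset V_n\otimes V_n$.
\end{lemma}

\begin{proof}
Induction on $n$ gives $D^{(n)}(gg')=\sum_{i+j=n}D^{(i)}(g)D^{(j)}(g')$,
so $\rho_c$ is a homomorphism. By the identity
$(D\otimes1)D=(1\otimes D)D$, applying $D$ to any one tensor factor of
$D^{(n)}g$ gives $D^{(n+1)}g$. Hence
$\rho_c(D^{(n)}g)=\sum_{m\ge n}\binom mnc^{m-n}D^{(m)}g$, which proves a).
Part b) follows. If $g\in V_{n+1}$, then $Dg$ is killed by both
$D^{(n)}\otimes1$ and $1\otimes D^{(n)}$, which proves c).
\end{proof}

\begin{lemma}\label{two}
Let $D\ne0$ be a shift of $A$ with $Dy=Dz=0$, and put $E=\fa{y,z}$. Then
$\ker D=E$ and $Dx\in E\otimes E$. If $Df=1\otimes1$, then $f\in F^*x+E$.
\end{lemma}

\begin{proof}
Let $n=\deg_Dx\ge1$, and let $m$ be the leading word of
$D^{(n)}x\in A\langle t\rangle$ in the degree-lexicographic order. It
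contains $t$. The substitution $x\mapsto m$ is injective on words in
$x,y,z$: in the image, the first letter other than $y,z$ locates the first
substituted copy of $m$, and we continue by induction. Hence the
substitution $x\mapsto D^{(n)}x$ is injective on $A$, and so
$\deg_D=n\deg_x$. Thus $\ker D=V_n=E$. Lemma \ref{basic} c) gives
$Dx\in E\otimes E$, whence $n=1$.

If $Df=1\otimes1$, then $\deg_xf=1$, so $f=f_0+\xi\cdot x$ with $f_0\in E$
and $\xi\in E\otimes E^{op}$. In the graded domain $E\otimes E^{op}$ we
have $\xi\cdot Dx=1$. Therefore $\xi\in F^*$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{constants}.}
Put $C=\ker D$, $\m=xA\oplus yA\oplus zA$ and $C_+=C\cap\m$.

\smallskip
\noindent{\it Step 1. A right ideal $J$ with $C_+\subset J\subset\m$ has
rank at least two.} Otherwise $J=uA$ with $u\in\m$. By Lemma \ref{basic}
b), $u\in C$ and $C=F+uC$. Induction on degree gives $C=F[u]$, which is
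commutative, a contradiction.

\smallskip
\noindent{\it Step 2. The right module $\m$ has a direct summand $K$ of
rank two with $C_+\subset K$ and $D(K)\subset K\otimes A$.} Write
$Da=\sum_mm\otimes\theta_m(a)$, where $m$ runs over all words. Choose a
shortest word $m$ such that $\theta=\theta_m$ is nonzero on one of
$x,y,z$. By the Leibniz rule, all words occurring on the left in any $Db$
are at least as long as $m$. For $a\in\m$, those in $aDb$ are therefore
longer than $m$, and $\theta(ab)=\theta(a)b$. So $\theta:\m\to A$ is a
nonzero homomorphism of right modules. Its image is free by (C1), so its
kernel $K$ is a direct summand of $\m$ of rank at most two. As
$C_+\subset K$, the rank is two.

The map $K\to(A/K)\otimes A$ induced by $D$ is also a homomorphism of
right modules, since $kDb\in K\otimes A$ for $k\in K$. Its target is free,
so its image is free and its kernel is a direct summand of $K$. The kernel
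contains $C_+$, so it has rank two by Step 1. Hence the image is zero.

\smallskip
\noindent{\it Step 3. Some basis of $K$ contains a constant.} Put
$B=A\langle t\rangle$. A basis of $K$ extends to a basis of $\m$, which
differs from $(x,y,z)$ by a matrix in $GL_3(A)$. It is therefore also a
basis of the right $B$-module $KB$. By Step 2, $\rho_c(KB)\subset KB$ for
all $c$, so $\rho(KB)=KB$. Thus each basis $e=(e_1,e_2)$ of $KB$
determines a matrix $U\in GL_2(B)$ by
$$\rho(e)=eU.$$
Setting $t=0$ turns $e$ and $\rho(e)$ into the same basis of $K$. Hence
$U|_{t=0}=1$. Moreover,
$$\rho^k(e)=eU^{[k]},\qquad U^{[k]}=U\rho(U)\cdots\rho^{k-1}(U).$$
Since $\rho^k=\rho_k$, all the pairs $\rho^k(e)$ lie in one
finite-dimensional space. So the degrees of the matrices $U^{[k]}$ are
bounded.

Let $P_1=GL_2(F)$, and let $P_2$ be the group of upper triangular matrices
over $B$ with diagonal entries in $F^*$. Both are preserved by $\rho$, and
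they generate $GL_2(B)$ by (C2). Choose $e$ and a factorization
$U=U_1\cdots U_\ell$, with $U_i\in P_1\cup P_2$, so that $\ell$ is least.

Suppose $\ell\ge2$. Consecutive factors do not lie in a common $P_i$.
Neither do $U_1$ and $U_\ell$, because the basis $eU_1$ has the matrix
$U_2\cdots U_{\ell-1}(U_\ell\rho(U_1))$. Hence $U^{[k]}$ is a product of
$k\ell$ factors taken alternately from $P_1\setminus P_2$ and
$P_2\setminus P_1$. The highest homogeneous component of a matrix in
$P_2\setminus P_1$ is $qE_{12}$, where $\deg q\ge1$ and $E_{12}$ is the
matrix unit. For $g\in P_1\setminus P_2$ we have
$E_{12}gE_{12}=g_{21}E_{12}\ne0$. So the product of the highest components
is nonzero, and $\deg U^{[k]}\ge k\ell/2$. This contradicts boundedness.

Thus $U\in P_1\cup P_2$. As $U|_{t=0}=1$, the first column of $U$ is
$(1,0)^T$, that is, $\rho(e_1)=e_1$. Comparing the terms of degree one in
$t$, we get $Du=0$ for $u=e_1|_{t=0}$.

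The constant $u$ belongs to a basis of $\m$, so $u\in\m\setminus\m^2$.
This proves a).

\smallskip
\noindent{\it Step 4. Proof of} b). Extend scalars to $L=F(\zeta)$, with
$\zeta$ transcendental. Apply Step 2 to $A_L$ with the free generators
$x$, $y$, $z'=z-\zeta$, and keep the notation $\m,K,B$ for this algebra.
Since $z'\in K$, we have $K=z'A_L\oplus vA_L$ for some $v\in xA_L+yA_L$.
The matrix $U$ of the basis $(z',v)$ has first column $(1,0)^T$. So its
other diagonal entry is a unit, and equals $1$ because $U|_{t=0}=1$. Thus
$\rho(v)-v\in z'B$.

After clearing denominators, $v=\sum\zeta^iv_i$ with $v_i\in xA+yA$. Put
$u=\sum z^iv_i\in A$. Then $u-v\in z'B$, and $z'B$ is $\rho$-stable, so
$$\rho(u)-u\in A\langle t\rangle\cap z'B.$$
This intersection is zero. Indeed, an element of $A\langle t\rangle$ is
uniquely a sum $\sum h_m(z)m$ over words $m$ not beginning with $z$, and
it lies in $z'B$ only if all $h_m(\zeta)=0$. So $u$ is a constant. As
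$v\notin\m^2$, some $v_i$ has a nonzero component of degree one in $x,y$.
The same is then true of $u$. \qed

\medskip
\noindent We turn to gradings. A {\it weight} is a triple
$\omega=(\omega_x,\omega_y,\omega_z)$ of elements of an ordered field. It
grades $A$ and the tensor powers of $A$. A derivation is {\it
$\omega$-homogeneous} if it changes all degrees by the same amount; its
kernel is then graded. An automorphism is {\it $\omega$-homogeneous} if it
preserves the grading.

\begin{lemma}[on leading parts]\label{leading}
Embed $A$ in a finitely generated free algebra $\widetilde A$, graded by
weights of its free generators. Let $\nu$ be the degree function, and let
$G\subset\widetilde A$ be the span of the highest forms $a^+$ of the
elements $a\in A$. Let $D$ be an admissible shift of $A$ such that
$$\delta=\max_{a\ne0}\bigl(\nu(Da)-\nu(a)\bigr)$$
exists. Define $D^+(a^+)$ to be the component of $Da$ of degree
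$\nu(a)+\delta$. Then $D^+$ is a homogeneous admissible shift of $G$.
\end{lemma}

\begin{proof}
The algebra $G$ is the associated graded algebra of $A$. Every
finite-dimensional subspace of $A$ has a basis with linearly independent
highest forms. So the filtration of $A^{\otimes n}$ by $\nu$ is the tensor
product filtration, and its associated graded space is $G^{\otimes n}$.
Hence $D^+$ is a well-defined nonzero derivation. The identities defining a
shift pass to $D^+$ on taking components of degree $\nu(a)+n\delta$ in
$A^{\otimes(n+1)}$.

The highest forms of elements of $\ker D$ lie in $\ker D^+$. Suppose they
all commute. Order words by weight, then by length, then
lexicographically. The leading words of elements of $\ker D$ then commute,
so there is at most one of each length. Thus the elements of $\ker D$ of
ordinary degree at most $n$ in $\widetilde A$ form a space of dimension at
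most $n+1$. By (C3) this dimension grows exponentially, a contradiction.
\end{proof}

\noindent When $\widetilde A=A$ is graded by $\omega$, we write $D_\omega$
for $D^+$. In this case $\delta$ exists and is attained at a variable, by
the Leibniz rule. It is convenient to record it as follows. Let
$\Supp D\subset\mathbb Z_{\ge0}^3$ consist of the multidegrees of the
monomials in $Dx$, $Dy$, $Dz$, increased by $(0,1,1)$, $(1,0,1)$, $(1,1,0)$
respectively. Then
$$N_D(\omega):=\max_{q\in\Supp D}\omega\cdot q
=\delta+\omega_x+\omega_y+\omega_z,$$
and $\Supp D_\omega$ is the set of points at which the maximum is
attained. For an $\omega$-homogeneous automorphism $\gamma$,
\begin{equation}\label{equiv}
N_{D^\gamma}(\omega)=N_D(\omega),\qquad
(D^\gamma)_\omega=(D_\omega)^\gamma.
\end{equation}
The weight $(1,1,0)$ plays a special role, and we put
$$D^*=D_{(1,1,0)},\qquad d(D)=N_D(1,1,0)\in\mathbb Z_{\ge0}.$$

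\begin{lemma}[on removing coefficients]\label{coeff}
Let $D$ be an admissible shift of $A$ with $Dz=0$, homogeneous for the
weight $(1,\lambda,0)$, where $\lambda$ is real and $0<\lambda\le1$.

\noindent a) If $\lambda=1$, then $D$ kills a reduced form $w$.

\noindent b) If $\lambda<1$, then either $Dy=0$, or $D(x+p)=0$ for some
$p\in\fa{y,z}$ homogeneous of weight $1$. Here $p=0$ unless $1/\lambda$ is
an integer.

\noindent If $D$ is also homogeneous for another weight $\omega$, then $w$
and $x+p$ can be chosen $\omega$-homogeneous.
\end{lemma}

\begin{proof}
For a word $W=u_1\cdots u_n$ in $x,y,t$, with $n\ge1$, write
$z^{i_0}u_1z^{i_1}\cdots u_nz^{i_n}$ as $z_0^{i_0}\cdots z_n^{i_n}W$. In
this way $W$ receives a coefficient in $F[z_0,\dots,z_n]$, on which
$\pi\in R$ acts as multiplication by $\pi(z_0,z_n)$. In particular
$A^{\otimes n}$ is a free $R$-module for $n\ge2$. Since $D$ is $R$-linear,
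$D(\pi u)=0$ implies $Du=0$ for $0\ne\pi\in R$.

By Theorem \ref{constants} b) there is a homogeneous constant with a
nonzero component in $M$. If $\lambda=1$ it lies in $M$, and we divide it
by the greatest common divisor of its coefficients. This proves a).

Let $\lambda<1$ and $Dy\ne0$. Then the constant is not in $Ry$, so it is
$\alpha x+P$, where $0\ne\alpha\in R$ and $P\in\fa{y,z}$ has weight $1$.
Choose such a constant with $\deg\alpha$ least. We must show that $\alpha$
is a scalar. This is clear if $P=0$. Otherwise $k=1/\lambda\ge2$ is an
integer and $P=Q(z_0,\dots,z_k)y^k$. Suppose $\alpha$ has an irreducible
factor $\pi$. Reversing all words if necessary, we may assume that $\pi$
involves $z_r$.

Among the words $W=utu'$ occurring in $Dy$, choose one with $u$ shortest.
Let $n$ be its length and $Y(z_0,\dots,z_n)\ne0$ its coefficient. By the
choice of $u$, the word $Wy^{k-1}$ arises in $DP$ only by differentiating
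the first $y$. So its coefficient is
$$Y(z_0,\dots,z_n)\,Q(z_0,z_n,z_{n+1},\dots,z_{n+k-1}).$$
As $DP=-\alpha Dx$, this product is divisible by the prime
$\pi(z_0,z_{n+k-1})$. Since $k\ge2$, the variable $z_{n+k-1}$ does not
occur in $Y$. Hence $\pi(z_0,z_k)$ divides $Q(z_0,\dots,z_k)$. We can then
divide $\alpha x+P$ by $\pi$, contrary to minimality. This proves b).

For the last assertion, in a) start from an $\omega$-homogeneous constant
in $M$, and recall that factors of homogeneous polynomials are homogeneous.
In b), replace $x+p$ by its $\omega$-homogeneous component containing $x$.
\end{proof}

\noindent The next lemma will be used twice to show that a form which is
not unimodular forces $z$ to be a constant.

\begin{lemma}\label{pin}
Let $G$ be a graded subalgebra of a free algebra with real weights, let
$z\in G$ be a free generator of weight $0$, and let $D$ be a homogeneous
shift of $G$ with $Dz\ne0$. Suppose that
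$$D\bigl((z-a)m_1+m_2(z-b)\bigr)=0,$$
where $a,b\in F$ and $m_1,m_2\in G$ are homogeneous of weight $1$. Then
there is a nonzero $g\in G$ with $\deg_Dg<\deg_Dz$ and $gm_1\in G(z-b)$.
\end{lemma}

\begin{proof}
Put $n=\deg_Dz$. The space $V_n$ is graded, and $V_n\cap(z-a)G=0$ by Lemma
\ref{basic} b). By Lemma \ref{basic} c) we can write
$Dz=\sum_iv_i\otimes g_i$, where the $v_i\in V_n$ are homogeneous and
linearly independent and $0\ne g_i\in V_n$. The hypothesis gives
$$\sum_iv_i\otimes g_im_1+\sum_im_2v_i\otimes g_i=0
\quad\text{in}\quad \frac{G}{(z-a)G}\otimes\frac{G}{G(z-b)}.$$
Grade this space by the weight of the left factor, and take the component
whose weight is the least weight of a $v_i$. The second sum does not
contribute to it. The $v_i$ remain independent modulo $(z-a)G$. So
$g_im_1\in G(z-b)$ for every $v_i$ of least weight.
\end{proof}

\begin{lemma}\label{form}
Let $D$ be an admissible shift of $A$, homogeneous for $(1,1,0)$. Then $D$
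kills a reduced form $w$ such that either $Dz=0$ or $w$ is unimodular.
\end{lemma}

\begin{proof}
By Lemma \ref{coeff} a) we may assume that $Dz\ne0$. Then
$F[z]\cap\ker D=F$, since $\deg_Dh(z)=\deg h\cdot\deg_Dz$. Taking a
homogeneous component of the constant in Theorem \ref{constants} a), we
obtain a nonzero constant $w=\alpha x+\beta y\in M$.

Suppose $\alpha R+\beta R\ne R$. After passing to the algebraic closure of
$F$, the polynomials $\alpha,\beta$ have a common zero $(a,b)$. So
$w=(z-a)m_1+m_2(z-b)$ with $m_1\in F[z]x+F[z]y$ and $m_2\in M$. Lemma
\ref{pin} gives $g\ne0$ with
$$gm_1\in(Ax+Ay)\cap A(z-b)=0.$$
Hence $m_1=0$, and $z-b$ is a factor of the constant $w$. This contradicts
$Dz\ne0$. So $w$ is unimodular, and in particular reduced.
\end{proof}

\begin{proposition}[on the degree decreasing step]\label{step}
Let $D$ be an admissible shift of $A$, and let $w$ be a reduced form with
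$D^*z=D^*w=0$. Assume that $Dz=0$ or that $w$ is not unimodular. Then
either $D$ is normal, or $d(D^\sigma)<d(D)$ for some
$\sigma=\sigma_{w,p}$. If $D$ and $w$ are $\omega$-homogeneous, then
$\sigma$ can be chosen $\omega$-homogeneous.
\end{proposition}

\begin{proof}
The idea is to lower the degree of $w$ while keeping the degrees of $x$ and
$y$. Write $w=\alpha x+\beta y$ and $I=\alpha R+\beta R$. By symmetry we may
assume that $\alpha\ne0$.

\smallskip
\noindent{\it Step 1. A family of degree functions.} Let $T(\cdot)$ denote
the tensor algebra of an $F[z]$-bimodule, so that $A=T(M)$. Submodules of
free $R$-modules are torsion-free, hence flat, over $F[z]$ on each side. So
an injection between two of them induces an injection of tensor algebras.
We may therefore embed $A$ in $\widetilde A=\fa{s,v,z}$ by
$$x=\beta s+v,\qquad y=-\alpha s,\qquad\text{so that}\quad w=\alpha v,$$
and we have inclusions
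$$G:=T(Is\oplus Rw)\ \subset\ H:=T(Rs\oplus Rw)\ \subset\ \widetilde A.$$
The algebra $H$ is free on $s,w,z$, and $G$ is generated by
$z,w,\alpha s,\beta s$. For real $\lambda\in[0,1]$ give $s,v,z$ the weights
$1,\lambda,0$, and let $\nu_\lambda$ be the degree function.

Let $A_{n,j}\subset M^{\otimes n}\subset A$ be the span of the products of
$n$ elements of $M$ of which at most $j$ lie outside $Rw$. (In this
paragraph tensor powers are taken over $F[z]$, and $A_{0,0}=F[z]$.) Since
$\alpha,\beta$ are coprime, taking the $s$-component identifies $M/Rw$ with
$Is$. So the part of $(Is\oplus Rw)^{\otimes n}$ of degree $j$ in $s$ maps
naturally onto $A_{n,j}/A_{n,j-1}$. Following this map by extraction of the
component of degree $j$ in $s$ gives the inclusion into $\widetilde A$.
Therefore an element of $A_{n,j}\setminus A_{n,j-1}$ has degree exactly $j$
in $s$, and its component of that degree lies in $G$. This has three
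consequences.
\begin{itemize}
\item $A\cap\fa{v,z}=\fa{w,z}$.
\item For $\lambda<1$, the highest forms of elements of $A$ span $G$.
\item Count $z,w,x,y$ as having degrees $0,\lambda,1,1$. Then each $u\in A$
is a linear combination of products of $z,w,x,y$ whose degrees, counted in
this way, are at most $\nu_\lambda(u)$.
\end{itemize}
By the last property and the Leibniz rule, the number
$\delta=\delta(\lambda)$ of Lemma \ref{leading} exists, and the function
$N(\lambda):=\delta(\lambda)+1+\lambda$ equals
\begin{equation}\label{four}
\max\bigl\{\nu_\lambda(Dz)+1+\lambda,\ \nu_\lambda(Dw)+1,\
\nu_\lambda(Dx)+\lambda,\ \nu_\lambda(Dy)+\lambda\bigr\}.
\end{equation}
It is the maximum of finitely many functions $i+j\lambda$ with
$i,j\in\mathbb Z_{\ge0}$, and $N(1)=d(D)$. For $0<\lambda<1$ let
$D_\lambda$ be the admissible shift of $G$ given by Lemma \ref{leading}.

\smallskip
\noindent{\it Step 2. We have $D_\lambda z=0$.} This is clear if $Dz=0$. So
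let $I\ne R$, and suppose $D_\lambda z\ne0$. For this step we may assume
that $F$ is algebraically closed. As $R/I$ is nonzero and
finite-dimensional, there are $a,b\in F$ and $\kappa\in R\setminus I$ with
$(z_l-a)\kappa,\ (z_r-b)\kappa\in I$. Put $e=\kappa s\in H$. The elements
$$m_1=e(z-b),\qquad m_2=-(z-a)e$$
lie in $G$, and $(z-a)m_1+m_2(z-b)=0$. By Lemma \ref{pin} there is a nonzero
$g\in G$ with $\deg_{D_\lambda}g<\deg_{D_\lambda}z$ and
$gm_1\in G(z-b)$. Cancelling $z-b$ in $H$, we get $ge\in G$.

Compare the decompositions
$$H=F[z]\oplus HsF[z]\oplus HwF[z],\qquad
G=F[z]\oplus G\cdot Is\oplus G\cdot Rw.$$
They show that $ge\in G\cdot Is$. Multiplication
$G\otimes_{F[z]}Rs\to H$ is injective, since it is a restriction of the
isomorphism $H\otimes_FsF[z]\to HsF[z]$. Therefore $g\otimes\bar\kappa=0$ in
$G\otimes_{F[z]}(R/I)$. By flatness of $G$, the latter space contains
$G\otimes_{F[z]}F\bar\kappa\cong G/G(z-a)$. So $g\in G(z-a)$, and
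$\deg_{D_\lambda}g\ge\deg_{D_\lambda}z$, a contradiction.

\smallskip
\noindent{\it Step 3. The shape of $N$.} By Step 2, $D_\lambda$ is
$R$-linear, so $\alpha D_\lambda(\beta s)=\beta D_\lambda(\alpha s)$ in the
free $R$-module $H\otimes H$. By coprimality there is $S\in H\otimes H$ with
$$D_\lambda(\alpha s)=\alpha S,\qquad D_\lambda(\beta s)=\beta S.$$
Setting $D_\lambda s=S$ extends $D_\lambda$ to a homogeneous derivation of
$H$. The identities defining a shift hold on $\alpha s$. They hold on $s$
because $H^{\otimes n}$ has no $R$-torsion for $n\ge2$. They then hold on
$H$, by the Leibniz formula for $D_\lambda^{(n)}$ and because
$(D_\lambda\otimes1-1\otimes D_\lambda)D_\lambda$ is a derivation. So Lemmas
\ref{two} and \ref{coeff} apply to $D_\lambda$ on $H=\fa{s,w,z}$. We note
two cases.
\begin{itemize}
\item[(i)] If $D_\lambda w=0$, then $S\in\fa{w,z}^{\otimes2}$. The maximum
\eqref{four} is attained only by the monomials of $\beta S$ in $Dx$ and of
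$-\alpha S$ in $Dy$, and these do not contain $s$. So near $\lambda$ the
graph of $N$ is a line through the origin.
\item[(ii)] If $D_\lambda s=0$, then $D_\lambda w\in\fa{s,z}^{\otimes2}$.
The maximum \eqref{four} is attained only by the monomials of
$D_\lambda w$, and these do not contain $v$. So $N$ is constant near
$\lambda$.
\end{itemize}
By Lemma \ref{coeff} b), one of these cases holds whenever $1/\lambda$ is
not an integer. As $N$ is convex and piecewise linear, it follows that
\begin{equation}\label{shape}
N(\lambda)=\max(n_0,\ n_1\lambda)\qquad(0\le\lambda\le1)
\end{equation}
for some $n_0,n_1\ge0$. So far we have not used the hypothesis on $D^*$.

\smallskip
\noindent{\it Step 4. The reduction.} Since $D^*z=D^*w=0$, at $\lambda=1$
only the last two entries of \eqref{four} can attain the maximum. So $N$ is
strictly increasing near $1$, and $d(D)=n_1>n_0$.

If $n_0=0$, then \eqref{four} at $\lambda=0$ shows that $Dz=Dw=0$ and that
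$Dx,Dy$ do not contain $s$. By Step 1, $D$ is normal.

Let $n_0>0$. Then $N$ has a corner at $\mu=n_0/n_1\in(0,1)$, so
$D_\mu w\ne0$ by (i). Lemma \ref{coeff} b) gives $p\in\fa{w,z}$, homogeneous
of $\nu_\mu$-degree $1$, with $D_\mu(s+p)=0$. The automorphism $(s+p,v,z)$
of $\widetilde A$ preserves the grading defining $\nu_\mu$, preserves $G$
and $H$, and restricts to $\sigma=\sigma_{w,p}$ on $A$.

Steps 1--3 apply to $D^\sigma$ with the same $w$. Let $N'$ be the resulting
function. We have $N'(\mu)=N(\mu)=n_0$ and $(D^\sigma)_\mu s=0$. By (ii),
$N'$ is a positive constant near $\mu$. The function $N'(\lambda)/\lambda$
is thus strictly decreasing near $\mu$, and it is nonincreasing on $(0,1]$
because $N'$ has the form \eqref{shape}. Hence
$$d(D^\sigma)=N'(1)<N'(\mu)/\mu=n_1=d(D).$$

Finally, let $D$ and $w$ be $\omega$-homogeneous. Extend the grading to
$\widetilde A$ by giving $v$ the weight $\omega_x$, and $s$ the weight
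$\omega_y$ minus the weight of $\alpha$. Then $D_\mu$ is homogeneous for this
grading too. By Lemma \ref{coeff} we can take $s+p$ homogeneous for it, and
then $\sigma$ is $\omega$-homogeneous.
\end{proof}

\begin{corollary}\label{fixz}
Let $D$ be an admissible shift of $A$ with $Dz=0$. Then $D^\gamma$ is normal
for some $\gamma\in\Gamma_z$. If $D$ is $\omega$-homogeneous, then $\gamma$
can be chosen $\omega$-homogeneous.
\end{corollary}

\begin{proof}
Apply Lemma \ref{coeff} a) to $D^*$, which kills $z$ and is
$\omega$-homogeneous if $D$ is. Then use Proposition \ref{step} and
induction on $d(D)$.
\end{proof}

\section{\bf Proofs of the main theorems}

\noindent To remove the assumption $Dz=0$, we minimize $N_D(\omega)$ over
coordinate systems and weights simultaneously. Call $\eta\in\mathbb Z^3$ a
{\it descent direction} for $(D,\omega)$ if $\eta_x+\eta_y+\eta_z=0$ and
$\eta\cdot q<0$ for all $q\in\Supp D_\omega$. In that case
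$$N_D(\omega+c\eta)<N_D(\omega)$$
for all sufficiently small $c>0$ in the ordered field under consideration.

\begin{lemma}[on descent directions]\label{descent}
Let $D$ be an admissible shift of $A$, and let $\omega$ be a weight with
$\omega_z>0$ and $D_\omega z=0$. After conjugating $D$ by an
$\omega$-homogeneous element of $\Gamma_z$, and possibly interchanging $x$
and $y$ together with their weights, one of the following holds.

\noindent a) $D_\omega y=D_\omega z=0$, every $q\in\Supp D_\omega$ has
$q_x=0$, and both $(1,-1,0)$ and $(1,0,-1)$ are descent directions.

\noindent b) $\omega_x-\omega_y\in\mathbb Z\omega_z$, and $(1,1,-2)$ is a
descent direction.

\noindent In both cases there is a descent direction whose only negative
entry is $\eta_z$.
\end{lemma}

\begin{proof}
By Corollary \ref{fixz} and \eqref{equiv}, we may assume that $D_\omega$ is
normal, with a reduced form $w=\alpha x+\beta y$. The $R$-linear map
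$D_\omega:M\to A\otimes A$ is nonzero with torsion-free target, so its kernel
is $Rw$. This kernel is graded, so $w$ divides a nonzero homogeneous element
and is itself $\omega$-homogeneous.

If $\alpha$ or $\beta$ lies in $F^*$, we may assume that $\beta\in F^*$.
Conjugating by the homogeneous $z$-linear automorphism $(x,w,z)$, we get
$D_\omega y=D_\omega z=0$. By Lemma \ref{two}, all $q\in\Supp D_\omega$ have
$q_x=0$ and $q_y,q_z\ge1$. This is case a).

Otherwise $\alpha$ and $\beta$ are both nonzero, being coprime. As
$\omega_z>0$, they are homogeneous polynomials of positive degree, and
$\omega_x-\omega_y=(\deg\beta-\deg\alpha)\omega_z$. In every word occurring
in an element of $\fa{w,z}$, the degree in $z$ is at least the total degree
in $x,y$. By normality, all $q\in\Supp D_\omega$ satisfy
$q_z\ge q_x+q_y$ and $q_z\ge1$. This is case b).
\end{proof}

\noindent{\bf Proof of Theorem \ref{normal}.}
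Order the field $\Lambda=\mathbb Q(\varepsilon)$ so that $\varepsilon$ is
positive and smaller than every positive rational number. For an element of
$\Lambda$ with no pole at $\varepsilon=0$, let $\st$ denote its value there;
this map preserves weak inequalities. Put
$$\Delta=\{\omega\in\Lambda^3:\ \omega_x,\omega_y,\omega_z\ge\varepsilon,\
\ \omega_x+\omega_y+\omega_z=1\},\qquad
r(D)=\min_{\omega\in\Delta}N_D(\omega).$$
The minimum exists, since $\Delta$ is a finite union of polygons on each of
which $N_D$ is linear.

By the lemmas of Dickson and Higman \cite{H}, every infinite sequence
$S_1,S_2,\dots$ of finite subsets of $\mathbb Z_{\ge0}^3$ has two terms
$S_i,S_j$, with $i<j$, such that each point of $S_i$ is coordinatewise at
most some point of $S_j$. Applied to supports, this shows that the values
$r(D)$ admit no infinite strictly decreasing sequence. So we may replace $D$
by a $\Gamma$-conjugate for which $r=r(D)$ is least. Fix $\omega\in\Delta$
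with $N_D(\omega)=r$. This situation is preserved by conjugation by
$\omega$-homogeneous elements of $\Gamma$, and by permuting the variables
together with their weights.

Let $\xi\in\mathbb Q_{\ge0}^3$ have coordinate sum $1$. Then
$(1-3\varepsilon)\xi+(\varepsilon,\varepsilon,\varepsilon)\in\Delta$, and
therefore
\begin{equation}\label{bound}
N_{D^\gamma}(\xi)\ge\st r\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

\smallskip
\noindent{\it Step 1. Locating $\omega$.} By Theorem \ref{constants} a),
$D_\omega$ has an $\omega$-homogeneous constant $u$ containing a variable,
say $z$, with a nonzero coefficient. All weights are positive, so no other
word of $u$ involves $z$. Thus $(x,y,u)$ is a homogeneous elementary
automorphism, and after conjugation by it we have $D_\omega z=0$. We may now
assume that one of the cases of Lemma \ref{descent} holds. By minimality,
every descent direction leads out of $\Delta$.

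In case a) this forces $\omega_y=\omega_z=\varepsilon$, and so
$r\in\mathbb Z\varepsilon$ and $r<\omega_x$. Then every $q\in\Supp D$ has
$q_x=0$. Hence $Dy=Dz=0$ and $Dx\in\fa{y,z}^{\otimes2}$. So $D$ is normal,
with $w=y$, and we are done.

In case b) it forces $\omega_z=\varepsilon$. Then
$\omega_x-\omega_y\in\mathbb Z\varepsilon$, and
$$\xi:=\st\omega=(\tfrac12,\tfrac12,0),\qquad
\st r=N_D(\xi)=\tfrac12d(D).$$

\smallskip
\noindent{\it Step 2. The weight $\xi$.} Lemma \ref{form}, applied to
$D_\xi=D^*$, gives a reduced form $w$ with $D^*w=0$.

Suppose $w$ is unimodular. Then some $z$-linear automorphism $\gamma$ sends
$y$ to $w$. It is $\xi$-homogeneous, so $N_{D^\gamma}(\xi)=\st r$ and
$(D^\gamma)_\xi\,y=0$. Since $\xi_y>0$, we can apply Lemma \ref{descent} over
$\mathbb Q$, with the roles of $y$ and $z$ exchanged. We obtain a
$\Gamma$-conjugate $D'$ with $N_{D'}(\xi)=\st r$, and a descent direction
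$\eta$ for $(D',\xi)$ whose only negative entry is $\eta_y$. For small
rational $c>0$ the weight $\xi+c\eta$ is nonnegative and
$N_{D'}(\xi+c\eta)<\st r$. This contradicts \eqref{bound}.

So $w$ is not unimodular, and $D^*z=0$ by Lemma \ref{form}. Proposition
\ref{step} now applies. By \eqref{bound}, no $\Gamma$-conjugate of $D$ has a
smaller value of $d$. Hence $D$ is normal. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Let $\phi=(f,g,h)$ be an automorphism of $A$, and put
$D=\partial^{\phi^{-1}}$. This is an admissible shift with $Df=1\otimes1$ and
$\ker D=\fa{g,h}$. Replacing $\phi$ by $\gamma^{-1}\phi$ replaces $D$ by
$D^\gamma$. By Theorem \ref{normal} we may thus assume that $D$ is normal,
with a reduced form $w=\alpha x+\beta y$.

We claim that $w$ is unimodular. From $\alpha Dx+\beta Dy=0$ and coprimality
we get $Dx=\beta S$ and $Dy=-\alpha S$ for some $S\in A\otimes A$. Suppose
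$\alpha,\beta$ have a common zero $(a,b)$ over the algebraic closure $\bar F$.
Let $\chi_c:A\to\bar F$ be the homomorphism sending $x,y,z$ to $0,0,c$. The
map $(\chi_a\otimes\chi_b)D:A\to\bar F$ vanishes on $x,y,z$, and hence on $A$
by the Leibniz rule. But its value at $f$ is $1$. This proves the claim.

After a further $z$-linear change we therefore have $Dy=Dz=0$. By Lemma
\ref{two},
$$\fa{g,h}=\fa{y,z},\qquad f\in F^*x+\fa{y,z}.$$
So $\phi$ is the product of the elementary automorphism $(f,y,z)$ and the
automorphism $(x,g,h)$. By the theorem of Czerniakiewicz \cite{Cz} and
Makar-Limanov \cite{ML}, all automorphisms of $\fa{y,z}$ are tame. Hence
$\phi\in\Gamma$.

If $h=z$ at the outset, then $Dz=0$, and we use Corollary \ref{fixz} in place
of Theorem \ref{normal}. All the changes made above then lie in $\Gamma_z$,
and so does $(f,y,z)$. The remaining factor $(x,g,z)$ is elementary, by Lemma
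\ref{two} applied to the shift which kills $x,z$ and sends $g$ to
$1\otimes1$. So it too lies in $\Gamma_z$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{lifting}.}
Elementary automorphisms lift, so tame ones do. Conversely, by Theorem
\ref{main} it suffices to check that the generators of $\Gamma$ have tame
abelianizations. This is clear for permutations. A $z$-linear automorphism
induces an element of $GL_2(F[z])$, which is a product of elementary and
diagonal matrices by the Euclidean algorithm.

Consider $\sigma_{w,p}$, where $w=\alpha x+\beta y$. The polynomials
$\alpha(z,z)$ and $\beta(z,z)$ are not both zero, since $z_l-z_r$ does not
divide both $\alpha$ and $\beta$. Write them as $ea$ and $eb$, with
$e,a,b\in F[z]$ and $a,b$ coprime. Choose $a',b'\in F[z]$ with $a'b-b'a=1$,
and put
$$X=a'x+b'y,\qquad Y=ax+by.$$
The image of $w$ in $F[x,y,z]$ is $eY$, so the image $\bar p$ of $p$ lies in
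$F[Y,z]$. The abelianization of $\sigma_{w,p}$ fixes $Y$ and $z$, and sends
$X$ to $X+e\bar p$. It is thus conjugate to an elementary automorphism by an
element of $GL_2(F[z])$, and so it is tame. \qed

\begin{remark}
The last proof shows that elements of $\Gamma_z$ induce automorphisms which
are tame over $F[z]$. So Theorem \ref{main} also contains the main theorem
of \cite{BY1}, in every characteristic.
\end{remark}

\noindent{\bf Proof of Corollary \ref{stable}.}
By Theorem \ref{main} it is enough to treat the generators of $\Gamma_z$. This
was done in \cite{DY,BY2}, and we recall the argument. By Suslin's theorem
\cite{Su}, $GL_3(R)$ is generated by elementary and diagonal matrices. This
handles the $z$-linear automorphisms. For $\sigma_{w,p}$, follow Smith
\cite{Sm} and take the tame automorphisms
$$\tau_1=(x+\beta t,\ y-\alpha t,\ z,\ t),\qquad \tau_2=(x,\ y,\ z,\ t+p).$$
Both fix $w$ and $z$, and hence $p$. Composing them as maps of the algebra, we
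find $\tau_2\tau_1\tau_2^{-1}\tau_1^{-1}=(x+\beta p,\ y-\alpha p,\ z,\ t)$.
\qed

\section{\bf Acknowledgements}

\noindent Several ideas used above come from earlier work. The generators of
$\Gamma_z$ are those of Drensky and Yu \cite{DY} and of Belov-Kanel and Yu
\cite{BY1,BY2}, and Lemma \ref{coeff} b) expresses the phenomenon behind the
sandwich and coefficient lemmas of \cite{BY1}. Coassociative derivations
$G\to G\otimes G$ are the infinitesimal bialgebras of Joni and Rota \cite{JR},
and $\partial$ is Voiculescu's free difference quotient \cite{V}. The use of
$\deg_D$, of leading parts and of Newton polytopes is modelled on the
commutative theory of locally nilpotent derivations, notably Rentschler
\cite{R} and Derksen, Hadas and Makar-Limanov \cite{DHM}. Step 3 in the proof
of Theorem \ref{constants} is a bounded orbit argument in the amalgam
decomposition of $GL_2$ due to Nagao and Cohn. Simplices of weights attached
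to coordinate systems were used for the tame group by Lamy and Przytycki
\cite{LP}, and the minimization in Section 3 is in the spirit of Kempf's
optimal one-parameter subgroups and of the Sarkisov program.

\begin{thebibliography}{99}

\bibitem{BY1} A.~Belov-Kanel and J.-T.~Yu, {\it On the lifting of the Nagata
automorphism}, arXiv:1011.3349.

\bibitem{BY2} A.~Belov-Kanel and J.-T.~Yu, {\it Stable tameness of
automorphisms of $F\langle x,y,z\rangle$ fixing $z$}, arXiv:1102.3292.

\bibitem{C} P.~M.~Cohn, {\it Free Ideal Rings and Localization in General
Rings}, Cambridge University Press, 2006.

\bibitem{Cz} A.~J.~Czerniakiewicz, {\it Automorphisms of a free associative
algebra of rank $2$. I, II}, Trans. Amer. Math. Soc. {\bf 160} (1971),
393--401; {\bf 171} (1972), 309--315.

\bibitem{DHM} H.~Derksen, O.~Hadas and L.~Makar-Limanov, {\it Newton polytopes
of invariants of additive group actions}, J. Pure Appl. Algebra {\bf 156}
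(2001), 187--197.

\bibitem{DY} V.~Drensky and J.-T.~Yu, {\it Automorphisms fixing a variable of
$K\langle x,y,z\rangle$}, arXiv:math/0406207.

\bibitem{H} G.~Higman, {\it Ordering by divisibility in abstract algebras},
Proc. London Math. Soc. (3) {\bf 2} (1952), 326--336.

\bibitem{JR} S.~A.~Joni and G.-C.~Rota, {\it Coalgebras and bialgebras in
combinatorics}, Stud. Appl. Math. {\bf 61} (1979), 93--139.

\bibitem{J} H.~W.~E.~Jung, {\it \"Uber ganze birationale Transformationen der
Ebene}, J. Reine Angew. Math. {\bf 184} (1942), 161--174.

\bibitem{BYE} A.~Kanel-Belov, J.-T.~Yu and A.~Elishev, {\it On the Zariski
topology of automorphism groups of affine spaces and algebras},
arXiv:1207.2045.

\bibitem{vdK} W.~van der Kulk, {\it On polynomial rings in two variables},
Nieuw Arch. Wiskunde (3) {\bf 1} (1953), 33--41.

\bibitem{K} S.~Kuroda, {\it Nagata's conjecture on a polynomial automorphism
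in positive characteristic}, preprint, 2026, arXiv:2609.14611.

\bibitem{LP} S.~Lamy and P.~Przytycki, {\it Presqu'un immeuble pour le groupe
des automorphismes mod\'er\'es}, Ann. H. Lebesgue {\bf 4} (2021), 605--651.

\bibitem{ML} L.~Makar-Limanov, {\it Automorphisms of a free algebra with two
generators}, Funct. Anal. Appl. {\bf 4} (1970), 262--264.

\bibitem{R} R.~Rentschler, {\it Op\'erations du groupe additif sur le plan
affine}, C. R. Acad. Sci. Paris S\'er. A {\bf 267} (1968), 384--387.

\bibitem{SU} I.~P.~Shestakov and U.~U.~Umirbaev, {\it The tame and the wild
automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc.
{\bf 17} (2004), 197--227.

\bibitem{Sm} M.~K.~Smith, {\it Stably tame automorphisms}, J. Pure Appl.
Algebra {\bf 58} (1989), 209--212.

\bibitem{Su} A.~A.~Suslin, {\it On the structure of the special linear group
over polynomial rings}, Math. USSR Izv. {\bf 11} (1977), 221--238.

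\bibitem{U} U.~U.~Umirbaev, {\it The Anick automorphism of free associative
algebras}, J. Reine Angew. Math. {\bf 605} (2007), 165--178.

\bibitem{UY} U.~U.~Umirbaev and J.-T.~Yu, {\it The strong Nagata conjecture},
Proc. Natl. Acad. Sci. USA {\bf 101} (2004), 4352--4355.

\bibitem{V} D.~Voiculescu, {\it The coalgebra of the free difference quotient
and free probability}, Internat. Math. Res. Notices (2000), no.~2, 79--106.

\end{thebibliography}

\end{document}
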